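\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Local limit theorems for triangular matrices]{Local limit theorems for products of triangular random matrices, with application to critical GARCH$(1,1)$ processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local limit theorem on the group of invertible triangular $d\times d$ matrices, for every $d$. More generally, we treat semidirect products $N\rtimes D$ in which an abelian group $D$ of rank $k$ contracts a nilpotent group $N$. For a centred, aperiodic and non-degenerate law $\mu$ with all logarithmic moments, $n^{p+k/2}\mu^{*n}$ converges to a non-zero Radon measure, which we identify. Here $p$ is the exponent of a cone, and it depends on the covariance of the diagonal part. Neither a density nor positive entries are required, so $\mu$ may have finite support. We also obtain the local limit theorem for the associated stochastic recurrence equation and apply it to bivariate GARCH$(1,1)$ processes at the boundary of stationarity.
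\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a Lie group $G$ and let
\begin{equation}\label{prod}
\Pi_n=g_1\cdots g_n,\qquad n\ge1,
\end{equation}
where $(g_t)$ is an i.i.d.\ sequence with law $\mu$. Our main example is the group of invertible upper triangular matrices. Another is a group of affine maps, for which \eqref{prod} describes $n$ steps of the stochastic recurrence equation (SRE)
\begin{equation}\label{sre}
\mathbf W_t=\mathbf A_t\mathbf W_{t-1}+\mathbf B_t .
\end{equation}
The \emph{local limit problem} asks for numbers $a_n$ and a non-zero Radon measure $\lambda$ such that
\begin{equation}\label{llt}
\lim_{n\to\infty}a_n\,\E f(\Pi_n)=\int_G f\,d\lambda,\qquad f\in C_c(G).
\end{equation}

The question goes back to Kawada and It\^o \cite{KI}, who treated compact groups. The abelian case is due to Stone \cite{St}. Bougerol \cite{Bo81} proved \eqref{llt} on semisimple groups under an absolute continuity condition, and Varj\'u \cite{Vj} proved it for Euclidean motions. For nilpotent groups see Breuillard \cite{Br}, Diaconis and Hough \cite{DH}, and B\'enard and Breuillard \cite{BB}. There are also recent local limit theorems for the logarithm of the norm of a matrix product or of its action on a vector \cite{BM,GQX}. They concern a real variable, not the matrix itself.

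Much less is known for solvable groups of exponential growth. Bougerol \cite{Bo83} treated a special class of laws on Iwasawa groups $NA$. The work closest to ours is that of Le Page and Peign\'e. They proved \eqref{llt} on $\R^d\rtimes(0,\infty)$, with $a_n=n^{3/2}$ in the centred case \cite{LP97}, and on its direct products with Euclidean spaces \cite{LP99}. These groups have a single root, and cancellations in the translation part are controlled by additional hypotheses such as the existence of a density. For general groups, Varopoulos \cite{Va96,Va21} found that regular symmetric walks return to a compact set either at a polynomial or at a stretched exponential rate. He also showed that the polynomial exponent comes from an exit problem for a cone. His results are upper and lower estimates. To our knowledge, \eqref{llt} has remained open for general laws on $3\times3$ triangular matrices, even for laws with a smooth density.

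We consider groups $G=N\rtimes D$ with $N$ nilpotent and $D$ abelian of rank $k$, such that some element of $D$ contracts $N$. The real and complex triangular groups and all Iwasawa groups are of this form. The contracting directions form a convex cone $K\subset\R^k$, which together with the covariance of the walk on $D$ determines a number $p\ge1$. Under the conditions of Section \ref{model} we prove the following.
\begin{itemize}
\item If $\mu$ is centred, the law of the associated SRE on $N$ at time $n$, multiplied by $n^{p/2}$, converges to an invariant Radon measure $\nu$ (Theorem \ref{chain}).
\item If $\mu$ is also aperiodic, \eqref{llt} holds with $a_n=n^{p+k/2}$. The limit is built from $\nu$, the Haar measure of $D$ and the analogue of $\nu$ for the inverse walk (Theorem \ref{main}).
\item For compactly supported laws with a drift, the same holds with an additional exponential factor (Corollary \ref{drift}).
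\end{itemize}
No smoothness of $\mu$ is assumed. In dimension one, $\nu$ is the invariant measure of Babillot, Bougerol and \'Elie \cite{BBE}. For other multivariate critical SREs see \cite{ABP,GMX}.

Our starting point is the way Damek, Matsui and \'Swi\k{a}tkowski \cite{DMS} study tails of \eqref{sre} for triangular $2\times2$ matrices. They split each matrix into a diagonal and a nilpotent part, solve the autonomous part of the system first, and write the rest as a series driven by it. The series is cut at a fixed lag, which is sent to infinity after the main limit has been taken. We follow this scheme at both ends of \eqref{prod}. Our series diverges, but it converges once the diagonal walk is conditioned to stay in a translate of $K$. Conditioning of this kind is familiar in rank one \cite{AGKV,LP97}, and in higher rank we rely on the theorems of Denisov and Wachtel \cite{DW15,DW19}.

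The main difficulty is that the diagonal walk may go far outside $K$ while the large terms of the series cancel. We must show that this is rare even on the scale $n^{-p-k/2}$. To do so we remove a block of steps just after the walk has left the cone. The remaining steps supply the power of $n$, and the block, which is independent of them, makes cancellation unlikely.

Section \ref{appl} gives explicit exponents for triangular matrices and for a bivariate GARCH$(1,1)$ model. Two cases are not settled here. If no root vanishes but $K$ is empty, we prove only that the decay is faster than every power (Proposition \ref{empty}). Groups with a vanishing root are not treated.

\section{Random walks on triangular groups}

We first describe the model. Then we study the diagonal part, the nilpotent part, and the paths that leave the cone.

\subsection{The model}\label{model}
Let $N\neq\{1\}$ be a connected, simply connected nilpotent Lie group, and fix a Euclidean norm on its Lie algebra $\mathfrak n$. Write $|u|=|\log u|$ for $u\in N$. The corresponding left-invariant Riemannian distance is complete and satisfies $\dist(1,u)\le|u|$. Let
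\[
D=\R^{k_1}\times\Z^{k_2}\times M,\qquad k=k_1+k_2\ge1,
\]
where $M$ is a compact abelian Lie group, and let $D$ act continuously on $N$ by automorphisms. We write $D$ multiplicatively. Each $g\in G=N\rtimes D$ has a unique form $g=u\delta$ with $u=u(g)\in N$ and $\delta=\delta(g)\in D$. Let $s(g)=s(\delta)\in\R^k$ be the projection of $\delta$ on the first two factors. The group $G$ acts on $N$ by $g\cdot w=u\,\delta w\delta^{-1}$, and the associated SRE is
\begin{equation}\label{chaindef}
W_t=g_t\cdot W_{t-1},\qquad W_0=w\in N.
\end{equation}
Thus $W_n$ has the law of $\Pi_n\cdot w$. With $g_j=u_j\delta_j$ we have
\begin{equation}\label{split}
\Pi_n=U_n\Delta_n,\qquad \Delta_n=\delta_1\cdots\delta_n,\qquad
U_{j+1}=U_j\,\Delta_ju_{j+1}\Delta_j^{-1},
\end{equation}
where $U_0=\Delta_0=1$. Put $S_n=s(\Delta_n)$.

Let $\chi_1,\dots,\chi_r:D\to\C^*$ be the weights of $D$ on $(\mathfrak n/[\mathfrak n,\mathfrak n])\otimes\C$. The \emph{roots} are the linear forms $\alpha_i$ on $\R^k$ given by $|\chi_i(\delta)|=e^{-\alpha_i(s(\delta))}$. We assume throughout that no $\alpha_i$ is zero. For each $i$, a common eigenvector of $D$ in the dual space gives a non-zero continuous homomorphism $b_i:N\to\C$ with $b_i(\delta u\delta^{-1})=\chi_i(\delta)b_i(u)$. We fix one. Then $G$ acts on $\C$ by the affine maps
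\begin{equation}\label{rho}
\rho_i(g)z=\chi_i(\delta)z+b_i(u),\qquad\text{and}\qquad b_i(g\cdot w)=\rho_i(g)b_i(w).
\end{equation}

We use the following conditions on a generic element $g$ with law $\mu$.
\begin{enumerate}
\item[(C1)] $\E(|s(g)|+\log^+|u(g)|)^q<\infty$ for every $q>0$.
\item[(C2)] $\E s(g)=0$ and the covariance matrix of $s(g)$ is invertible.
\item[(C3)] $\P(\rho_i(g)z=z)<1$ for every $i$ and every $z\in\C$.
\item[(C4)] $\delta(g)$ is not concentrated on a coset of a proper closed subgroup of $D$.
\end{enumerate}
Condition (C3) holds whenever the support of $\mu$ generates a dense subgroup, because $\rho_i(G)$ contains non-zero translations.

We assume (C1)--(C3) in the rest of this section. After a linear change of coordinates in $\R^k$, the covariance of $s(g)$ is the identity. Each of the four conditions passes to the law $\check\mu$ of $g^{-1}$; for (C1) use $|u(g^{-1})|\le Ce^{C|s(g)|}|u(g)|$. Objects associated with $\check\mu$ carry a check. The letters $c,C,C_q$ denote positive constants whose values may change from line to line.

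Define the open convex cone
\[
K=\{y\in\R^k:\ \alpha_i(y)>0\text{ for all }i\}.
\]
If $K\neq\emptyset$, fix $y_*\in K$ and put $c_i=\alpha_i(y_*)$. Otherwise put $c_i=1$. Let
\begin{gather*}
h(y)=\min_i\frac{\alpha_i(y)}{c_i},\qquad T_x=\inf\{j\ge0:h(S_j)\le-x\},\\
\tau_y=\inf\{j\ge0:y+S_j\notin K\}.
\end{gather*}
The function $h$ is Lipschitz and superadditive, and $T_x<\infty$ a.s. If $K\ne\emptyset$, then $T_x=\tau_{xy_*}$, and $\tau_y\le\tau_{y'}$ whenever $y'-y\in K$.

\subsection{The diagonal part}
We shall use the standard moment bound and Esseen's concentration bounds \cite{Es}. For $n,t\ge1$ and $q>0$,
\begin{gather}
\E\max_{j\le n}|S_j|^q\le C_qn^{q/2},\label{mom}\\
\sup_{z}\P(|S_n-z|\le t)\le \frac{Ct^k}{n^{k/2}},\qquad
\sup_{a}\P(|\alpha_i(S_n)-a|\le t)\le \frac{Ct}{\sqrt n}.\label{conc}
\end{gather}
We also need two known limit theorems. Let $\varphi$ be the standard Gaussian density on $\R^k$.

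\begin{theorem}[Stone \cite{St}]\label{stone}
Assume {\rm(C4)}. There is a Haar measure $d\delta$ on $D$ such that, for every $\psi\in C_c(D)$,
\[
\sup_{\delta'\in D}\Big|n^{k/2}\,\E\psi(\Delta_n\delta'^{-1})-\varphi\big(s(\delta')/\sqrt n\big)\int\psi\,d\delta\Big|\to0 .
\]
\end{theorem}

This is usually stated for trivial $M$, and the compact factor is added as follows. By \eqref{conc} and uniform approximation, it suffices to treat $\psi=\psi_0\otimes\xi$ with $\xi$ a non-trivial character of $M$. By \eqref{conc} again, we may approximate $\psi_0$ in the norm $\sum_{z\in\Z^k}\sup_{z+[0,1]^k}|\cdot|$ by a function whose Fourier transform has compact support. Fourier inversion and (C4) then show that the expectation is exponentially small, uniformly in $\delta'$.

Until Section \ref{leave} we assume $K\ne\emptyset$. Up to a constant factor, there is a unique positive harmonic function $\Theta$ on $K$ that vanishes on $\partial K$. It is homogeneous of some degree $p\ge1$, and \emph{this defines $p$}. Let $\theta$ be the probability density proportional to $\Theta(v)e^{-|v|^2/2}\mathbf 1_K(v)$.

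\begin{theorem}[Denisov and Wachtel]\label{dw}
There is a function $V:K\to[0,\infty)$, not identically zero, such that for every $y\in K$ the measures
\[
n^{p/2}\,\P(S_n/\sqrt n\in\cdot\,,\ \tau_y>n)
\]
converge weakly to $V(y)\theta(v)\,dv$.
\end{theorem}

This is \cite[Theorems 1 and 3]{DW15}, extended to all convex cones in \cite{DW19}. For $k=1$ it is classical. The number $p$ and the density $\theta$ are the same for $\mu$ and $\check\mu$.

\begin{lemma}
For $y,z\in\R^k$ and $n,t\ge1$,
\begin{align}
\P(\tau_y>n)&\le C(1+|y|)^pn^{-p/2},\label{a}\\
\P(\tau_y>n,\ |S_n-z|\le t)&\le C(1+|y|)^pt^kn^{-(p+k)/2},\label{b}\\
\P(T_t>n,\ |S_n|\le t)&\le Ct^{2p+k}n^{-p-k/2}.\label{c}
\end{align}
\end{lemma}

\begin{proof}
Choose $y_0$ with $V(y_0)>0$. Let $x$ be large and $l=\lceil x^2\rceil$. By Theorem \ref{dw}, the event $\{\tau_{y_0}>l,\ S_l\in\sqrt l\,(y_*+K)\}$ has probability at least $cx^{-p}$. On this event $y_0+S_l\in xy_*+K$. The Markov property gives
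\[
cx^{-p}\,\P(\tau_{xy_*}>n)\le\P(\tau_{y_0}>n+l)\le Cn^{-p/2}.
\]
Since $\tau_y\le\tau_{xy_*}$ for $x=C(1+|y|)$, this proves \eqref{a}.

For the other bounds we may assume $n\ge2$. To get \eqref{b}, apply \eqref{a} to the first half of the steps and \eqref{conc} to the second half. On the event in \eqref{c}, the reversed walk $\check S_j=S_{n-j}-S_n$ satisfies $h(\check S_j)>-Ct$ for $j\le n/2$. This depends only on the second half of the steps, and by \eqref{a} it has probability at most $Ct^pn^{-p/2}$. Given those steps, apply \eqref{b} to the first half.
\end{proof}

The next lemma is a form of the local theorem of \cite{DW15} that does not require a lattice. Put
\begin{equation}\label{kappa}
\kappa=2^{p+k/2}\int_K\theta(v)^2\,dv .
\end{equation}

\begin{lemma}\label{bridge}
Assume {\rm(C4)} and take independent walks with laws $\mu$ and $\check\mu$. Let $y,z\in K$, $\psi\in C_c(D)$, and let $m/n\to1/2$, $m'/n\to1/2$. Then
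\[
n^{p+k/2}\,\E\big[\psi(\Delta_m\check\Delta_{m'}^{-1});\ \tau_y>m,\ \check\tau_z>m'\big]\to\kappa V(y)\check V(z)\int\psi\,d\delta .
\]
\end{lemma}

\begin{proof}
The functions $F_m(\delta)=m^{(p+k)/2}\E[\psi(\Delta_m\delta^{-1});\tau_y>m]$ are uniformly bounded by \eqref{b}. We claim that
\begin{equation}\label{Fm}
F_m(\delta^{(m)})\to V(y)\theta(v)\int\psi\,d\delta
\qquad\text{whenever}\quad s(\delta^{(m)})/\sqrt m\to v\in K.
\end{equation}
Let $0<\eps<1/2$ and $l=\lfloor\eps m\rfloor$. Suppose that $m$ is large, $\psi(\Delta_m(\delta^{(m)})^{-1})\ne0$ and $m-l<\tau_y\le m$. Then $\max_{j\le l}|S_m-S_{m-j}|\ge c\sqrt m$, where $c$ depends on $v$. This inequality has probability $O(\eps)$ by \eqref{mom}. Given the last $l$ steps, we apply \eqref{b} to the others. It follows that replacing $\{\tau_y>m\}$ by $\{\tau_y>m-l\}$ changes $F_m(\delta^{(m)})$ by $O(\eps)$.

After this replacement, apply Theorem \ref{stone} to the last $l$ steps and Theorem \ref{dw} to the first $m-l$. The limit is
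\[
\frac{V(y)\int\psi\,d\delta}{(1-\eps)^{p/2}}\int\eps^{-k/2}\varphi\Big(\frac{v-\sqrt{1-\eps}\,v'}{\sqrt\eps}\Big)\theta(v')\,dv' .
\]
Since $\theta$ is bounded and continuous, letting $\eps\to0$ gives \eqref{Fm}. Now \eqref{Fm} and Theorem \ref{dw} for $\check\mu$ yield
\[
(m')^{p/2}\,\E[F_m(\check\Delta_{m'});\check\tau_z>m']\to V(y)\check V(z)\int\psi\,d\delta\int\theta^2\,dv,
\]
which is the assertion.
\end{proof}

\subsection{The nilpotent part}
We now cut the product defining $U_n$ at a fixed lag $J$, which will run through powers of $2$. For $y\in K$ define a finite measure on $N$ by
\[
\nu_y^J(\phi)=\E[\phi(U_J)V(y+S_J);\ \tau_y>J].
\]

\begin{lemma}\label{nil}
Fix $y\in K$ and $w\in N$. There are numbers $\eps_J\to0$ such that
\begin{equation}\label{lag}
\P\big(\tau_y>n,\ \dist(U_J,\Pi_n\cdot w)>\eps_J\big)\le CJ^{-1/8}n^{-p/2},\qquad n\ge J\ge2.
\end{equation}
As $J\to\infty$, the measures $\nu_y^J$ converge weakly to a measure $\nu_y$ of mass $V(y)$. Moreover,
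\begin{equation}\label{nuy}
n^{p/2}\,\P(\Pi_n\cdot w\in\cdot\,,\ \tau_y>n)\to\nu_y\quad\text{weakly}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\mathfrak n$ is nilpotent, every weight of $D$ on $\mathfrak n\otimes\C$ is a product of one or more of the $\chi_i$. On each generalized weight space, $\Ad\delta$ is the weight times a unipotent matrix that is polynomial in $s(\delta)$. Hence, on $\mathfrak n$,
\begin{equation}\label{Ad}
\|\Ad\delta\|\le C(1+|s(\delta)|)^Ce^{-c\,h(s(\delta))}\qquad\text{if } h(s(\delta))\ge0 .
\end{equation}
By \eqref{split} and left invariance,
\begin{equation}\label{series}
\dist(U_J,\Pi_n\cdot w)\le\sum_{j=J}^{n-1}\|\Ad\Delta_j\|\,|u_{j+1}|+\|\Ad\Delta_n\|\,|w| .
\end{equation}

Let $L\in[J,n]$ be a power of $2$ and put $L'=\min(2L,n)$. Let $E_L$ be the event that $\tau_y>L'$ and at least one of the following holds:
\[
\min_{L\le j\le L'}h(S_j)\le L^{1/4},\qquad \max_{j\le L'}|S_j|>L,\qquad \max_{j\le L'}\log^+|u_j|>L^{1/8}.
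\]
The last two inequalities have probability $O(L^{-q})$ for every $q$. If the first holds and $\tau_y>L'$, then for some $i$
\[
-\alpha_i(y)<\min_{L\le j\le L'}\alpha_i(S_j)\le c_iL^{1/4}.
\]
This minimum equals $\alpha_i(S_L-S_{L/2})$ plus a function of the steps outside $(L/2,L]$. Those steps also determine $\{\tau_y>L/2\}$. Conditioning on them and using \eqref{conc} and \eqref{a}, we get
\[
\P(E_L)\le CL^{-p/2-1/4}.
\]
If $n\le4L$, this is at most $CL^{-1/4}n^{-p/2}$. If $n>4L$, we use the Markov property at time $2L$ and \eqref{a}, and then \eqref{mom} and H\"older's inequality with a large exponent $q$:
\begin{align*}
\P(E_L,\ \tau_y>n)&\le Cn^{-p/2}\,\E[(1+|S_{2L}|)^p;E_L]\\
&\le C_qn^{-p/2}L^{p/2}\,\P(E_L)^{1-1/q}\le CL^{-1/8}n^{-p/2}.
\end{align*}
If $\tau_y>n$ and no $E_L$ occurs, then \eqref{Ad} bounds \eqref{series} by
\[
\eps_J=C(1+|w|)\sum_{L\ge J}L^Ce^{L^{1/8}-cL^{1/4}},
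\]
which tends to zero. Summing the probabilities over $L$ proves \eqref{lag}.

Let $\phi$ be bounded by $1$ and $1$-Lipschitz. The Markov property at time $J$, Theorem \ref{dw} and the domination \eqref{a} give $n^{p/2}\E[\phi(U_J);\tau_y>n]\to\nu^J_y(\phi)$. In particular $\nu_y^J$ has mass $V(y)$. By \eqref{lag},
\[
\limsup_{n\to\infty}\big|n^{p/2}\E[\phi(\Pi_n\cdot w);\tau_y>n]-\nu_y^J(\phi)\big|\le C(\eps_J+J^{-1/8}),
\]
uniformly in $\phi$. Hence $(\nu_y^J)_J$ is Cauchy in the bounded Lipschitz metric. It has a weak limit because $N$ is complete and separable, and \eqref{nuy} follows.
\end{proof}

Put $\nu_y=0$ for $y\notin K$. By \eqref{nuy}, $\nu_y\le\nu_{y'}$ when $y'-y\in K$. Therefore the increasing limit
\begin{equation}\label{nu}
\nu=\lim_{x\to\infty}\nu_{xy_*+z}
\end{equation}
exists, does not depend on $z\in\R^k$, and is non-zero. That it is finite on compact sets will be part of Theorem \ref{chain}.

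\subsection{Paths that leave the cone}\label{leave}
In this subsection $K$ may be empty. We first bound the probability of a near cancellation in the scalar recursions \eqref{rho}. The proof exchanges neighbouring steps, a device used on nilpotent groups in \cite{DH}.

\begin{lemma}\label{anti}
For all $a,q>0$ there is $C$ such that, for all $i$ and $\ell\ge1$,
\[
\sup_{z,z'\in\C}\P\big(|\rho_i(\Pi_\ell)z-z'|\le e^{-a\ell}\big)\le C\ell^{-q}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Write $f_j=\rho_i(g_j)$. The difference
\[
\omega_j=f_{2j}\circ f_{2j-1}-f_{2j-1}\circ f_{2j}
\]
is a constant function, which we regard as a complex number. Suppose that $\omega_1=0$ a.s. Since $\alpha_i\ne0$, Fubini's theorem would give an affine map of slope different from $1$ that commutes with $f_1$ a.s. Its unique fixed point would be fixed by $f_1$ a.s., contrary to (C3). So there is $\beta>0$ with $\eps:=\P(\beta\le|\omega_1|\le2\beta)>0$. Call $j$ \emph{good} if $\beta\le|\omega_j|\le2\beta$.

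Let $(\sigma_j)_{j\le\ell/2}$ be independent fair $\{0,1\}$-valued variables, independent of the walk. Exchange $g_{2j-1}$ and $g_{2j}$ whenever $\sigma_j=1$. This preserves the law of the sequence and every $\Delta_{2j}$, and it replaces $\rho_i(\Pi_\ell)z$ by
\begin{equation}\label{swap}
\rho_i(\Pi_\ell)z+\sum_{j\le\ell/2}\sigma_j\,\chi_i(\Delta_{2j-2})\,\omega_j .
\end{equation}

Put $Y_j=\log|\chi_i(\Delta_{2j-2})|$. Let $I$ be a largest set of good indices $j\le\ell/2$ whose values $Y_j$ are at mutual distance at least $2$. When the numbers $t_j=e^{Y_j}|\omega_j|$, $j\in I$, are put in increasing order, successive ratios are at least $e^2/2>3$. So if the other $\sigma_j$ are fixed, two different choices of $(\sigma_j)_{j\in I}$ give values of \eqref{swap} at distance at least $\frac12\min_It_j$. If $\min_jY_j\ge-a\ell/2$, this distance exceeds $2e^{-a\ell}$, and at most one choice lands in the given disc. The probability in the lemma is therefore at most
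\begin{equation}\label{two}
\E\,2^{-|I|}+\P(\min\nolimits_jY_j<-a\ell/2).
\end{equation}
The second term is $O(\ell^{-q})$ by \eqref{mom}.

For the first term, let $m=\lfloor\sqrt{\ell/2}\rfloor$ and take $m$ disjoint windows of $m$ consecutive indices. In a given window, let $X$ be the number of good indices. Let $X'$ be the number of ordered pairs $(j,j')$ in that window, including $j=j'$, with $|Y_j-Y_{j'}|<2$. By \eqref{conc}, $\E X'\le Cm^{3/2}$. Hence, with probability at least $1/2$, both $X\ge\eps m/2$ and $X'\le4Cm^{3/2}$.

Join two good indices of the window if their values $Y_j$ differ by less than $2$. By Tur\'an's theorem this graph has an independent set of size at least $X^2/X'$. So the event just described implies $|I|\ge c\sqrt m$. The pairs $(X,X')$ of different windows are independent, and thus $\E\,2^{-|I|}\le2^{-m}+2^{-c\sqrt m}$. Inserting this in \eqref{two} completes the proof.
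\end{proof}

The next lemma is the key estimate. It shows that this small probability multiplies the correct power of $n$.

\begin{lemma}\label{cut}
Fix $w\in N$ and a compact set $\mathcal C\subset N$. For $1\le x\le n/4$ let
\[
\Omega_{n,x}=\{\Pi_n\cdot w\in\mathcal C,\ T_x\le n-x\}.
\]
Then, for every $q>0$,
\begin{equation}\label{cut1}
\P(\Omega_{n,x})\le C_qx^{-q}.
\end{equation}
If $K\neq\emptyset$, then also
\begin{align}
\P(\Omega_{n,x},\ T_{3x}>n)&\le C_qx^{-q}n^{-p/2},\label{cut2}\\
\P(\Omega_{n,x},\ T_{3x}>n,\ |S_n|\le x)&\le C_qx^{-q}n^{-p-k/2}.\label{cut3}
\end{align}
\end{lemma}

\begin{proof}
Put $T=T_x$, $\ell=\lfloor x\rfloor$ and $\Lambda=g_{T+1}\cdots g_{T+\ell}$. Remove these $\ell$ steps by setting $g'_j=g_j$ for $j\le T$ and $g'_j=g_{j+\ell}$ for $j>T$. By the strong Markov property, $(g'_j)$ is i.i.d.\ with law $\mu$, and $\Lambda$ is a copy of $\Pi_\ell$ independent of $(g'_j)$. The time $T$ is a function of $(g'_j)$.

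On $\{T\le n-x\}$ we have $\Pi_n=\Pi_T\Lambda R$ with $R=g'_{T+1}\cdots g'_{n-\ell}$. Let $i$ be the first index with $\alpha_i(S_T)\le-c_ix$. Then $\rho_i(\Pi_T)$ expands distances by at least $e^{c_ix}$. Since $b_i$ is bounded on $\mathcal C$, it follows from \eqref{rho} that on $\Omega_{n,x}$
\[
|\rho_i(\Lambda)z-z'|\le Ce^{-c_ix},\qquad\text{where}\quad z=b_i(R\cdot w),\quad z'=\rho_i(\Pi_T)^{-1}0 .
\]
Here $i,z,z'$ are functions of $(g'_j)$. By Lemma \ref{anti}, for every event $E'$ determined by $(g'_j)$,
\begin{equation}\label{factor}
\P(\Omega_{n,x}\cap E')\le C_qx^{-q}\,\P(E').
\end{equation}
In particular \eqref{cut1} holds.

Let $S'$ be the walk associated with $(g'_j)$ and let $\xi=|s(\Lambda)|$. We have $S'_j=S_j$ for $j\le T$ and $S'_j=S_{j+\ell}-s(\Lambda)$ for $j\ge T$. Put
\[
E'(t)=\{h(S'_j)>-t\text{ for all }j\le n-\ell,\ \ |S'_{n-\ell}|\le t\}.
\]
The event in \eqref{cut3} implies $E'(C_0(x+\xi))$ for a constant $C_0\ge1$. By \eqref{c}, $\P(E'(t))\le Ct^{2p+k}n^{-p-k/2}$ for $t\geq1$. On $\{\xi\le x\}$ we use \eqref{factor} with $E'=E'(2C_0x)$. On $\{\xi>x\}$ we use only the independence of $\xi$ and $S'$. The probability in \eqref{cut3} is thus at most
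\[
C_qn^{-p-k/2}\big(x^{2p+k-q}+\E[\xi^{2p+k};\xi>x]\big).
\]
Since $\ell\le x$, the expectation decays faster than every power of $x$ by \eqref{mom}. As $q$ is arbitrary, \eqref{cut3} follows. For \eqref{cut2}, drop the condition on $S'_{n-\ell}$ from $E'(t)$ and use \eqref{a} in place of \eqref{c}.
\end{proof}

\section{Main results}

\subsection{Local behavior of the recurrence equation}
We begin with the chain \eqref{chaindef}, for which aperiodicity is not needed.

\begin{theorem}\label{chain}
Assume {\rm(C1)--(C3)} and $K\ne\emptyset$. Then the measure $\nu$ in \eqref{nu} is a non-zero Radon measure on $N$, invariant for \eqref{chaindef}. For every starting point $w$ and every $\phi\in C_c(N)$,
\[
\lim_{n\to\infty}n^{p/2}\,\E\phi(W_n)=\int_N\phi\,d\nu .
\]
\end{theorem}

\begin{proof}
We may assume $\phi\ge0$. Let $\mathcal C$ be its support. We claim that, for $x\ge1$,
\begin{equation}\label{rest1}
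\limsup_{n\to\infty}n^{p/2}\,\P(\Pi_n\cdot w\in\mathcal C,\ T_x\le n)\le C/x .
\end{equation}
Given this, \eqref{nuy} shows that the lower and upper limits of $n^{p/2}\E\phi(W_n)$ lie between $\nu_{xy_*}(\phi)$ and $\nu_{xy_*}(\phi)+C/x$. Letting $x\to\infty$ proves that $\nu(\phi)$ is finite and equals the limit.

To prove \eqref{rest1}, put $\eta=1/(2p+3)$ and let $n$ be large. We first treat exits that come too late for Lemma \ref{cut}. Let $1\le t\le n^\eta$ and $l=n-\lceil t\rceil$. If $n-t<T_t\le n$, then $T_t>\lfloor n/2\rfloor$, and for some $i$
\[
0<\alpha_i(S_l)+c_it\le\max_{l\le j\le n}|\alpha_i(S_j-S_l)| .
\]
Condition on the steps outside $(\lfloor n/2\rfloor,l]$ and apply \eqref{conc}. Together with \eqref{a} and \eqref{mom}, this gives
\begin{equation}\label{late}
\P(n-t<T_t\le n)\le Ct^{p+1}n^{-(p+1)/2}.
\end{equation}

Consider the levels $t=x,2x,4x,\dots$ that do not exceed $n^\eta$, and let $t_*$ be the last one. On the event in \eqref{rest1}, let $t$ be the largest of these levels with $T_t\le n$. There are three possibilities.
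\begin{itemize}
\item $T_t>n-t$. By \eqref{late} these events have total probability $o(n^{-p/2})$, because $\eta(p+1)<1/2$.
\item $t=t_*$ and $\Omega_{n,t_*}$ occurs. This has probability $o(n^{-p/2})$ by \eqref{cut1}, because $t_*>n^\eta/2$.
\item $t<t_*$ and $\Omega_{n,t}$ occurs. Then $T_{3t}\ge T_{2t}>n$. By \eqref{cut2} with $q=1$, these events have total probability at most $Cx^{-1}n^{-p/2}$.
\end{itemize}
This proves \eqref{rest1}.

It remains to check invariance. Condition on $g_1$ in \eqref{nuy}, using \eqref{a} for domination. For $y\in K$ we obtain
\[
\nu_y(\phi)=\E\int\phi(g\cdot v)\,\nu_{y+s(g)}(dv).
\]
Take $y=xy_*$ and let $x\to\infty$. By \eqref{nu} and monotone convergence, $\nu(\phi)=\E\int\phi(g\cdot v)\,\nu(dv)$.
\end{proof}

\subsection{The local limit theorem on the group}
Recall that $\check\nu$ is the measure \eqref{nu} for $\check\mu$, that $d\delta$ is the Haar measure of Theorem \ref{stone}, and that $\kappa$ is given by \eqref{kappa}.

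\begin{theorem}\label{main}
Assume {\rm(C1)--(C4)} and $K\ne\emptyset$. Then, for every $f\in C_c(G)$,
\begin{equation}\label{limit}
\lim_{n\to\infty}n^{p+k/2}\,\E f(\Pi_n)=\kappa\int_N\int_D\int_Nf(u\,\delta\,v^{-1})\,\nu(du)\,d\delta\,\check\nu(dv).
\end{equation}
The right-hand side defines a non-zero Radon measure $\lambda$ on $G$, and $\mu*\lambda=\lambda*\mu=\lambda$.
\end{theorem}

\begin{proof}
We may assume $f\ge0$. Let $m=\lceil n/2\rceil$ and $m'=n-m$. Read the product from its right end by putting
\[
\check\Pi_j=g_n^{-1}\cdots g_{n-j+1}^{-1}=\check U_j\check\Delta_j,\qquad j\le n .
\]
This is a walk with law $\check\mu$, and its first $m'$ steps are independent of $g_1,\dots,g_m$. Since $\Pi_n=\Pi_m\check\Pi_{m'}^{-1}$,
\begin{equation}\label{three}
\Pi_n=U_m\,\Delta_n\,\check U_{m'}^{-1},\qquad\Delta_n=\Delta_m\check\Delta_{m'}^{-1}.
\end{equation}
The two halves leave the cone by the amounts
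\[
H=-\min_{j\le m}h(S_j),\qquad\check H=-\min_{j\le m'}h(\check S_j).
\]
Put $Z=\max(H,\check H)$. We treat $\{Z<x\}$ and $\{Z\ge x\}$ separately.

\emph{The main part.} Fix $x\ge1$ and $y=xy_*$, so that $\{Z<x\}=\{\tau_y>m,\check\tau_y>m'\}$. Choose a non-negative $\psi\in C_c(D)$ equal to $1$ on the projection of the support of $f$. Define measures on $N\times D\times N$ by
\[
Q_n(\Phi)=n^{p+k/2}\,\E\big[\psi(\Delta_n)\Phi(U_m,\Delta_n,\check U_{m'});\ Z<x\big].
\]
Let $Q_n^J$ be defined in the same way with $U_J,\check U_J$ in place of $U_m,\check U_{m'}$. Applying \eqref{a} to one half and \eqref{b} to the other shows that the total masses are bounded in $n$.

Let $\Phi$ be bounded and Lipschitz. Apply \eqref{lag} with $w=1$ to one half and \eqref{b} to the other, and then exchange the halves. With $\eps_J$ chosen to serve for both $\mu$ and $\check\mu$, we get for $n\ge2J$
\begin{equation}\label{QJ}
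|Q_n(\Phi)-Q_n^J(\Phi)|\le C(\eps_J+J^{-1/8}).
\end{equation}

Next condition on the first $J$ steps of both halves. Lemma \ref{bridge} applies to the remaining steps, with starting points $y+S_J$ and $y+\check S_J$. The test function is a translate of $\delta\mapsto\psi(\delta)\Phi(U_J,\delta,\check U_J)$. By \eqref{a} and \eqref{b}, the normalized conditional expectation is dominated by the integrable variable $C(1+|S_J|)^p(1+|\check S_J|)^p$. Since $d\delta$ is translation invariant,
\[
\lim_{n\to\infty}Q_n^J(\Phi)=\kappa\iiint\psi(\delta)\Phi(u,\delta,v)\,\nu_y^J(du)\,d\delta\,\check\nu_y^J(dv).
\]
Let $J\to\infty$. By Lemma \ref{nil} and \eqref{QJ}, $Q_n$ converges weakly to $\kappa\,\nu_y\otimes\psi\,d\delta\otimes\check\nu_y$. We may therefore take the bounded continuous function $\Phi(u,\delta,v)=f(u\delta v^{-1})$. In view of \eqref{three},
\begin{equation}\label{mainpart}
n^{p+k/2}\,\E[f(\Pi_n);Z<x]\to\lambda_x(f),
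\end{equation}
where $\lambda_x$ is the right-hand side of \eqref{limit} with $\nu_{xy_*},\check\nu_{xy_*}$ in place of $\nu,\check\nu$.

\emph{The remainder.} Let $\mathcal F$ be the support of $f$. Take $x$ so large that $|s(g)|\le x$ and $h(\pm s(g))\ge-x$ on $\mathcal F$. We use Lemma \ref{cut} with $w=1$ and $\mathcal C=u(\mathcal F\cup\mathcal F^{-1})$.

Let $x\le t\le n/4$, and suppose that $\Pi_n\in\mathcal F$ and $t\le Z<2t$. For $m\le j\le n$ we have $S_j=S_n+\check S_{n-j}$, so $h(S_j)>-3t$ by superadditivity. Hence $T_{3t}>n$. If $H\ge t$, then $T_t\le m\le n-t$, and the event in \eqref{cut3} occurs at level $t$. If $\check H\ge t$, the same holds for the reversed walk, because $\check\Pi_n=\Pi_n^{-1}\in\mathcal F^{-1}$. Therefore
\[
\P(\Pi_n\in\mathcal F,\ t\le Z<2t)\le Ct^{-1}n^{-p-k/2}.
\]
In the same way, \eqref{cut1} at level $n/4$ gives $\P(\Pi_n\in\mathcal F,Z\ge n/4)\le C_qn^{-q}$ for every $q$. Summing over $t=x,2x,4x,\dots$, we obtain
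\begin{equation}\label{rest2}
\limsup_{n\to\infty}n^{p+k/2}\,\P(\Pi_n\in\mathcal F,\ Z\ge x)\le C/x .
\end{equation}

By \eqref{mainpart} and \eqref{rest2}, the lower and upper limits of $n^{p+k/2}\E f(\Pi_n)$ lie between $\lambda_x(f)$ and $\lambda_x(f)+C/x$. Since $\lambda_x(f)$ increases to $\lambda(f)$, this proves \eqref{limit} and the finiteness of $\lambda(f)$. The measure $\lambda$ is non-zero because $\nu$ and $\check\nu$ are.

Finally, $g\,u\,\delta=(g\cdot u)\,\delta(g)\,\delta$. So the invariance of $\nu$ and of $d\delta$ gives $\mu*\lambda=\lambda$. Inversion exchanges the roles of $\nu$ and $\check\nu$, which gives $\lambda*\mu=\lambda$.
\end{proof}

If the support of $\mu$ generates a dense subsemigroup of $G$, the invariance shows that $\lambda$ has full support. The limit \eqref{limit} is then positive for every non-zero $f\ge0$.

\subsection{Laws with a drift, and the empty cone}
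For compactly supported laws, the centring assumption is removed by the usual exponential change of measure.

\begin{corollary}\label{drift}
Let $K\neq\emptyset$. Suppose that $\mu$ has compact support and satisfies {\rm(C3)} and {\rm(C4)}, and that $\P(\langle\zeta,s(g)\rangle>0)>0$ for every $\zeta\ne0$. Put $\gamma=\min_\zeta\E e^{\langle\zeta,s(g)\rangle}$. Then there is $p\ge1$ such that $\gamma^{-n}n^{p+k/2}\mu^{*n}$ converges vaguely to a non-zero Radon measure.
\end{corollary}

\begin{proof}
The Laplace transform is smooth and tends to infinity with $|\zeta|$, so it attains its minimum at some $\zeta_0$. The law $\tilde\mu=\gamma^{-1}e^{\langle\zeta_0,s\rangle}\mu$ is centred, compactly supported and equivalent to $\mu$. It therefore satisfies (C1)--(C4). Since $s$ is a homomorphism, $\mu^{*n}=\gamma^ne^{-\langle\zeta_0,s\rangle}\tilde\mu^{*n}$. Apply Theorem \ref{main} to $\tilde\mu$, with $p$ computed from the covariance of $\tilde\mu$.
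\end{proof}

In particular, \eqref{llt} holds for every compactly supported law that satisfies (C4) and whose support generates a dense subsemigroup. We next show that, when no root vanishes, the condition $K\ne\emptyset$ is necessary for a polynomial rate.

\begin{proposition}\label{empty}
Assume {\rm(C1)--(C3)}, and suppose that no $\alpha_i$ is zero and $K=\emptyset$. Then $\P(\Pi_n\in\mathcal F)=O(n^{-q})$ for every compact $\mathcal F\subset G$ and every $q$.
\end{proposition}

\begin{proof}
Put $x=n^{1/3}$. By \eqref{cut1} it suffices to bound $\P(T_x>n/2)$. Since $K=\emptyset$, Gordan's theorem gives a relation $\sum a_i\alpha_i=0$ with $a_i\ge0$ and, say, $a_1>0$. So $T_x>n/2$ implies $|\alpha_1(S_j)|\le Cx$ for all $j\le n/2$. Divide this time interval into blocks of length $\lceil C'x^2\rceil$ with $C'$ large. By \eqref{conc}, the increment of $\alpha_1(S)$ over a block lies in $[-2Cx,2Cx]$ with probability at most $1/2$. Hence $\P(T_x>n/2)\le2^{-cn^{1/3}}$ for large $n$.
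\end{proof}

\section{Application to triangular matrices and GARCH$(1,1)$ processes}\label{appl}

We use one elementary computation twice. Suppose that $K$ is defined by two linearly independent roots, and let $\varrho$ be the correlation of $\alpha_1(s(g))$ and $\alpha_2(s(g))$. In coordinates with identity covariance, $K$ is the product of a planar wedge of angle $\arccos(-\varrho)$ and $\R^{k-2}$. In polar coordinates $(R,\vartheta)$ on the wedge, $\Theta=R^p\sin(p\vartheta)$ with
\begin{equation}\label{wedge}
p=\frac{\pi}{\arccos(-\varrho)} .
\end{equation}

Let $d\ge2$, and let $G$ be the group of invertible upper triangular $d\times d$ matrices over $\R$ or $\C$, or its subgroup with positive diagonal. Let $D$ be the group of diagonal matrices in $G$.

\begin{corollary}\label{tri}
Let $(\mathbf A_t)$ be i.i.d.\ in $G$, with generic element $\mathbf A=[A_{ij}]$. Assume that
\begin{enumerate}
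\item $\log\max(\|\mathbf A\|,\|\mathbf A^{-1}\|)$ has all moments, and $\E\log|A_{ii}|=0$ for all $i$;
\item the diagonal of $\mathbf A$ satisfies {\rm(C4)};
\item $\P\big(A_{i,i+1}=z(A_{i+1,i+1}-A_{ii})\big)<1$ for all $i<d$ and $z\in\C$.
\end{enumerate}
Then $n^{p+d/2}\,\P(\mathbf A_n\cdots\mathbf A_1\in\cdot)$ converges vaguely to a non-zero Radon measure on $G$. Here $p$ is the exponent of the cone $\{y_1<\dots<y_d\}$ for the covariance $\Sigma$ of $(\log|A_{ii}|)_{i\le d}$. In particular,
\[
p+\frac d2=\begin{cases}
2&\text{if }d=2,\\[2pt]
\dfrac32+\dfrac{\pi}{\arccos(-\varrho)}&\text{if }d=3,\\[8pt]
d^2/2&\text{if $\Sigma$ is a multiple of the identity},
\end{cases}
\]
where $\varrho$ is the correlation of $\log|A_{22}/A_{11}|$ and $\log|A_{33}/A_{22}|$.
\end{corollary}

\begin{proof}
The product has the law of $\mathbf A_1\cdots\mathbf A_n$. Let $N$ be the unipotent subgroup of $G$ and $s(\mathbf A)=(\log|A_{ii}|)_i$. The quotient $\mathfrak n/[\mathfrak n,\mathfrak n]$ is the first superdiagonal. So we may take
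\[
\rho_i(\mathbf A)z=\frac{A_{ii}z+A_{i,i+1}}{A_{i+1,i+1}},\qquad\alpha_i(y)=y_{i+1}-y_i,\qquad i<d,
\]
together with the complex conjugate actions in the complex case. Thus (3) is (C3). The matrix $\Sigma$ is invertible by (C4), and (C1), (C2) follow from (1). Theorem \ref{main} applies with $k=d$.

For $d=2$ the cone is a half-plane and $p=1$. For $d=3$ use \eqref{wedge}. If $\Sigma$ is a multiple of the identity, then $\Theta(y)=\prod_{i<j}(y_j-y_i)$, which has degree $d(d-1)/2$.
\end{proof}

We finish with Bollerslev's constant conditional correlation model \cite{Bol}. Let $X_{i,t}=\sigma_{i,t}Z_{i,t}$, $i=1,2$, where the vectors $(Z_{1,t},Z_{2,t})$ are i.i.d.\ with mean zero and unit variances. The volatilities satisfy
\[
\sigma_{i,t}^2=A_{i,t}\,\sigma_{i,t-1}^2+a_{0i},\qquad A_{i,t}=a_iZ_{i,t-1}^2+\beta_i,
\]
with $a_{0i},a_i,\beta_i>0$. Then $\mathbf W_t=(\sigma_{1,t}^2,\sigma_{2,t}^2)'$ solves \eqref{sre} with diagonal matrices. A stationary solution exists when both $\E\log A_{i,t}$ are negative. We consider the boundary case.

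\begin{corollary}
Assume that $(Z_{1,t},Z_{2,t})$ has a Lebesgue density and that $\E\log A_{1,t}=\E\log A_{2,t}=0$. Let $\varrho$ be the correlation of $\log A_{1,t}$ and $\log A_{2,t}$. There is a non-zero invariant Radon measure $\nu$ on $\R^2$ such that, for every deterministic $\mathbf W_0$ and every $\phi\in C_c(\R^2)$,
\[
\lim_{n\to\infty}n^{\pi/(2\arccos(-\varrho))}\,\E\phi(\sigma_{1,n}^2,\sigma_{2,n}^2)=\int\phi\,d\nu .
\]
\end{corollary}

\begin{proof}
Take $N=\R^2$ and let $D=(0,\infty)^2$ act diagonally, so that $K$ is the negative quadrant. Since $A_{i,t}\ge\beta_i$ and $\E A_{i,t}<\infty$, condition (C1) holds. The vector $(\log A_{1,t},\log A_{2,t})$ is centred and has a density, which gives (C2). If $A_{i,t}z+a_{0i}=z$ a.s., then $z\neq0$ and $A_{i,t}$ is constant, which is impossible. So (C3) holds. The result follows from Theorem \ref{chain} and \eqref{wedge}.
\end{proof}

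Theorem \ref{chain} with $k=1$ gives the rate $n^{-1/2}$ for each volatility separately. The joint rate, in contrast, varies continuously with the correlation $\varrho$.

\end{document}
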